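\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\be}{\mathbf e}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\newcommand{\As}{\mathrm{As}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
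\DeclareMathOperator{\Eis}{Eis}

\title[Hermitian Ikeda lifts and the highest descent]{Hermitian Ikeda lifts and the highest descent\\ for all Arthur parameters of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields, and let $\psi=\boxplus_i\mu_i[d_i]$ be an elliptic Arthur parameter of a unitary group. We study the Fourier--Jacobi or Bessel descent of depth $\sum_i\deg\mu_i$. We prove that it sends an irreducible discrete representation with parameter $\psi$ either to zero or to an irreducible discrete representation, whose parameter has every $d_i$ lowered by one. Modulo its kernel, it is a bijection onto the whole discrete spectrum with the lowered parameter. Takeda's construction of even-degree Hermitian Ikeda lifts is an instance of depth two. In that case we find that his lifts span all holomorphic cusp forms with the given parameter, for every positive index.
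\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ikeda \cite{Ik01,Ik08} lifted elliptic cusp forms to Siegel and Hermitian cusp forms of higher degree. Over totally real fields, the Siegel case is due to Ikeda and Yamana \cite{IY}, and the Hermitian case in odd degree to Yamana \cite{Ya}. Takeda \cite{Ta} recently treated even degree $m$, using the theta components of index $S$ of Yamana's lift of degree $m+1$. He proved \cite[Theorem~1.1]{Ta} that they span a nonzero multiplicity-free space of cusp forms on $\U_{m,m}$, found its Arthur parameter, and showed that its isomorphism class does not depend on $S$. His construction passes from a parameter $\mu[m+1]$ to a twist of $\mu[m]$, where $\mu$ has rank two and comes from a Hilbert cusp form.

For larger $\mu$, such operations belong to the theory of automorphic descent of Ginzburg, Rallis and Soudry \cite{GRS}. Their descent passes from a residual representation with parameter $\mu[2]$ to a generic cuspidal representation; Morimoto \cite{Mor} proved its irreducibility for even unitary groups. Ginzburg, Jiang and Soudry \cite{GJS} and Liu \cite{Liu} composed two descents to obtain surjections between certain sets of representations of symplectic and metaplectic groups. These sets are attached to one cuspidal representation with nonzero central value, and injectivity is obtained when certain residual representations are irreducible \cite[Theorems~1.4 and~1.5]{Liu}. Descents of Eisenstein series induced from Speh representations are computed in \cite{GS}.

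Our aim is to prove that, for unitary groups, the descent is always a bijection modulo its kernel. We allow every quadratic extension, every unitary group of a skew-Hermitian space and every elliptic parameter. There is no condition at any place and none on central values.

Let $W$ be a skew-Hermitian space over $E/F$, and let $\psi=\boxplus_{i=1}^l\mu_i[d_i]$ be an elliptic parameter for $\U(W)$, with $\mu_i$ cuspidal on $\GL_{m_i}(\A_E)$. Write $\cA_\psi(W)$ for the space of square-integrable automorphic forms with parameter $\psi$. We call $k=\sum_im_i$ the \emph{depth} of $\psi$. For $S\in F^\times$, Section~\ref{sec:descent} defines a space $W_{k,S}$ of dimension $k$ and, when $W=W_{k,S}\perp W'$, a descent $\cD_S$ from $\U(W)$ to $\U(W')$. For odd $k$ it is a Bessel coefficient, and we put $\chi_k=1$. For even $k$ it is a Fourier--Jacobi coefficient formed with a splitting character $\chi$, and we put $\chi_k=\chi$. Define
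\[
 \psi^-=\mathop{\boxplus}_{i=1}^l(\mu_i\otimes\chi_k^{-1})[d_i-1],
\]
where terms $\mu[0]$ are omitted. Let $\cA_\psi^S(W)$ be the orthogonal complement in $\cA_\psi(W)$ of the largest subrepresentation killed by $\cD_S$.

\begin{thm}\label{thm:main}
Let $\psi$ be an elliptic parameter of depth $k$ for $\U(W)$, and let $W=W_{k,S}\perp W'$.
\begin{enumerate}
\item For every irreducible $\Pi\subset\cA_\psi(W)$, the descent $\cD_S(\Pi)$ is contained in $\cA_{\psi^-}(W')$, and it is zero or irreducible.
\item The descent is onto: $\cD_S(\cA_\psi(W))=\cA_{\psi^-}(W')$.
\item The map $\Pi\mapsto\cD_S(\Pi)$ is a bijection from the irreducible subrepresentations of $\cA_\psi^S(W)$ to those of $\cA_{\psi^-}(W')$. It induces a bijection on isomorphism classes, which preserves the multiplicities in these two spaces.
\end{enumerate}
\end{thm}

Descents of depth greater than $k$ vanish on $\cA_\psi(W)$, so $\cD_S$ is the highest one. For even $k$ the space $W_{k,S}$ is hyperbolic, and the image in (2) is the same for every $S$. The inverse of the bijection in (3) can be iterated. It is an Ikeda lifting for an arbitrary discrete representation of an arbitrary unitary group.

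Let $p(\psi)$ be the partition with parts $k_j=\sum_{d_i\ge j}m_i$. Jiang \cite[Conjecture~4.2]{Ji} predicts that, on a quasi-split group, some member of the packet has a Fourier coefficient of type $p(\psi)$. The bijection shows that each rational orbit of this type singles out one representation, on any inner form.

\begin{cor}\label{cor:orbit}
Let $f\in\operatorname{Lie}\U(W)(F)$ be nilpotent of Jordan type $p(\psi)$. The largest subrepresentation of $\cA_\psi(W)$ on which the Fourier coefficient attached to $f$ vanishes has a nonzero irreducible orthogonal complement.
\end{cor}

In depth two we obtain a stronger form of Takeda's theorem. His notation is recalled in Section~\ref{sec:ikeda}.

\begin{cor}\label{cor:ikeda}
Let $E/F$ be a CM extension, let $h$ be a primitive Hilbert cusp form as in \cite{Ta}, and let $m\ge2$ be even. For every totally positive $S$, the image of Takeda's map $I^\kappa_{m,S}(h;\,\cdot)$ is the space of all holomorphic cusp forms on $\U_{m,m}$ with parameter $\psi_m(h)$. In particular, all such forms have the same scalar weight.
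\end{cor}

The proof starts from the idea of \cite{GJS} that descents of indices $-S$ and $S$ compose to a Whittaker coefficient of a constant term. Three further points are needed for general $\psi$: the descent is square-integrable, every $d_i$ can be raised by two through residues of Eisenstein series, and this raising is reversible. For the second point we apply the Langlands--Shahidi method to a degenerate Whittaker coefficient. If the largest $d_i$ is raised first, all $L$-values that might vanish cancel. Such poles have been studied through normalized intertwining operators by M{\oe}glin \cite{Moe}. For the third point we adapt the argument of Kang, Kashiwara, Kim and Oh \cite{KKKO}, in the form of Lapid and M\'inguez \cite{LM}, to unitary groups over all local fields. Socles of this kind for split $p$-adic classical groups were studied by Atobe \cite{At}. The deformations of Fourier coefficients follow Gomez, Gourevitch and Sahi \cite{GGS}, and the use of leading exponents goes back to Langlands and Franke \cite{Fr}.

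From endoscopy, Theorem~\ref{thm:main} uses only the decomposition into near equivalence classes (Theorem~\ref{thm:arthur}). That result rests on \cite{Mok}, completed by the preprints \cite{AGIKMS,HD}. Unlike \cite{Ta}, we do not identify the local components of the descent at ramified places.

Section~\ref{sec:prelim} collects the facts we quote. Section~\ref{sec:descent} defines the descent and compares it with other coefficients. Sections~\ref{sec:L2}, \ref{sec:residual} and~\ref{sec:socle} treat the three points above. Section~\ref{sec:global} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:orbit}, and Section~\ref{sec:ikeda} returns to Hermitian Ikeda lifts.

\subsection*{Notation}
Write $\A=\A_F$, $[G]=G(F)\backslash G(\A)$ and $\nu=|\det|$. Fix a nontrivial character $\be$ of $F\backslash\A$, and a unitary Hecke character $\chi$ of $E$ that restricts to the quadratic character of $E/F$. The conjugate dual of a representation $\rho$ of a general linear group is $\rho^*$. The symbols $\times$ and $\rtimes$ denote normalized induction. The hyperbolic plane is $\HH$. If $W=W_0\perp\HH^n$, then $P_n$ is the parabolic subgroup of $\U(W)$ with Levi factor $\GL_n(E)\times\U(W_0)$, and $V_n$ is its unipotent radical. A \emph{split place} is a finite place $v$ of $F$ split in $E$. For such $v$ and $w\mid v$, we identify $\U(W)(F_v)$ with $\GL_N(E_w)$, where $N=\dim W$.

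Automorphic forms are smooth but need not be $K$-finite, and representations of real groups are Casselman--Wallach representations. A space of functions is \emph{invariant} if it is stable under adelic right translation. We write $\cV\approx\cV'$ if the two spaces have the same closure for locally uniform convergence.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cuspidal supports}
A cuspidal representation of $\GL_n(\A_E)$ has the form $\rho=\rho_0\nu^{e(\rho)}$ with $\rho_0$ unitary and $e(\rho)$ real. We call $e(\rho)$ its exponent, and we use the same term for local characters. For a finite multiset $X$ of cuspidal representations, put
\[
 \deg X=\sum_{\rho\in X}\deg\rho,\qquad e(X)=\sum_{\rho\in X}e(\rho)\deg\rho .
\]
The \emph{slope} of $X$ is $e(X)/\deg X$. A \emph{segment} is a set $\{\rho,\rho\nu,\dots,\rho\nu^{a-1}\}$. We write $X_w$ for the local supercuspidal support of $X$.

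\begin{lem}\label{lem:smo}
If $X_w=X'_w$ for almost all $w$ above split places, then $X=X'$.
\end{lem}

\begin{proof}
This is a form of a theorem of Ramakrishnan \cite{Ra}. Choose $w'$ above a split place at which $X$ and $X'$ are unramified, and a character $\eta$ of $E^\times\A^\times\backslash\A_E^\times$ ramified at $w'$. At almost all inert places $\eta$ is trivial. So $X\eta+X'$ and $X+X'\eta$ agree at almost all places, and they are equal by \cite[II, Theorem~4.4]{JS}. Now compare the members that are unramified at $w'$.
\end{proof}

Let $\varphi$ be an automorphic form on $\U(W)$. Decompose its normalized constant term along $P_n$ according to the cuspidal support on the factor $\GL_n$ \cite[III.3.2]{MW95}. This gives \emph{components} $\varphi^X$ with $\deg X=n$, which we regard as functions on $\U(W)(\A)$. Let $\cW^X\varphi$ be the Whittaker coefficient of $\varphi^X$ on $\GL_n$, and put $\cW_n=\sum_{\deg X=n}\cW^X$. For an invariant space $\cV$, let $\cV^X$, $\cW^X(\cV)$ and $\cW_n(\cV)$ be the spaces of restrictions of these functions to $\U(W_0)(\A)$. Components for other parabolic subgroups, and for $\GL_n$, are defined in the same way. Langlands' criterion \cite[I.4.11]{MW95} reads
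\begin{equation}\label{eq:L2}
 \cV\subset L^2\iff e(X)<0\ \text{ whenever $X\ne\emptyset$ and $\cV^X\ne0$}.
\end{equation}
On $\GL_n$, square-integrability always refers to $\GL_n(\A_E)^1$. By \cite{MW89}, an irreducible square-integrable representation of $\GL_n$ is the Speh representation attached to a segment.

\subsection{Arthur parameters}
A conjugate self-dual cuspidal $\mu$ has sign $\pm1$ if $L(s,\mu,\As^\pm)$ has a pole at $s=1$. An \emph{elliptic parameter} for $\U(W)$ is a formal sum $\psi$ of pairwise distinct terms $\mu_i[d_i]$, where $\mu_i$ has sign $(-1)^{N+d_i}$ and $\sum m_id_i=N$. The same $\mu$ may occur with several $d$. Let $[\psi]$ be the sum of the segments $\{\mu_i\nu^{-(d_i-1)/2},\dots,\mu_i\nu^{(d_i-1)/2}\}$. A multiset has at most one decomposition into segments of slope zero, so $[\psi]$ determines $\psi$.

\begin{thm}[{\cite{Mok}, \cite[Theorem~2.1]{CZ}, \cite{Shin}}]\label{thm:arthur}
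The discrete spectrum of $\U(W)$ is an orthogonal sum of spaces $L^2_\psi$, indexed by the elliptic parameters. Every irreducible constituent of $L^2_\psi$ has the Satake parameters determined by $[\psi]$ at almost all places, and the infinitesimal character determined by $[\psi]$.
\end{thm}

The space $\cA_\psi(W)$ of smooth vectors in $L^2_\psi$ is therefore admissible and semisimple. We identify an invariant subspace of it with its closure. The projections to $K$-types are finite-dimensional, so it does not matter whether we use $L^2$ or locally uniform convergence. For $W=0$ the space is $\mathbb C$.

We say that an invariant space $\cV$ \emph{has support $[\psi]$} if each of its cuspidal data $\rho_1\otimes\dots\otimes\rho_r\otimes\sigma_0$ satisfies
\[
 \sum_j(\rho_j+\rho_j^*)+[\psi_0]=[\psi],
\]
where $\psi_0$ is the parameter of $\sigma_0$. A square-integrable space with support $[\psi]$ lies in $\cA_\psi(W)$.

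\subsection{Split places}
Let $v$ be a split place at which all $\mu_i$ are unramified. Each $\mu_{i,w}$ is induced from characters whose exponents lie in $(-\frac12,\frac12)$ and have sum zero \cite[I, Corollary~2.5]{JS}. Put
\[
 \pi_{\psi,v}=\mathop{\times}_{i}\ \mathop{\times}_{\xi\in\mu_{i,w}}\xi\circ{\det}_{d_i}=Z(\Delta_1)\times\dots\times Z(\Delta_k),
\]
in the notation of Zelevinsky \cite{Ze}. The centres of the $k$ segments $\Delta_a$ have exponents in $(-\frac12,\frac12)$. Hence the segments are unlinked and $\pi_{\psi,v}$ is irreducible. An irreducible $\Pi\subset\cA_\psi(W)$ has $\Pi_v\simeq\pi_{\psi,v}$ for almost all split $v$.

\begin{lem}\label{lem:jacquet}
Let $\cV$ be an invariant space of automorphic forms that is $\pi_{\psi,v}$-isotypic at $v$, and let $X$ be unramified at $v$.
\begin{enumerate}
\item If $\cW^X(\cV)\ne0$, then $X_w$ is contained in $\sum_i\mu_{i,w}\nu^{-(d_i-1)/2}$.
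\item Suppose that $X$ is a segment, that $\cV^X\ne0$, and that the components $\varphi^X$ are square-integrable on $\GL_n$. Then $X$ has slope less than $\frac12$.
\end{enumerate}
\end{lem}

\begin{proof}
The Jacquet module of $\pi_{\psi,v}$ of type $(n,N-n)$ has a filtration whose first factors are $Z(\Delta_1')\times\dots\times Z(\Delta'_k)$, where $\Delta'_a$ is an initial part of $\Delta_a$. Such a product has a generic subquotient only if each $\Delta'_a$ has length at most one. This proves (1).

The centres of the $\Delta'_a$ have exponents less than $\frac12$. The multisegment of any subquotient is obtained by replacing linked pairs by their union and intersection \cite[Theorem~7.1]{Ze}, and this does not increase the largest centre. The local component of a Speh representation of slope $x$ has a segment whose centre has exponent at least $x$. This proves (2).
\end{proof}

\section{Construction of the descent}\label{sec:descent}

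\subsection{Heisenberg data}
Let $G=\U(W)$, with Lie algebra $\fg$. A \emph{Heisenberg datum} $(\fu,f)$ consists of the Lie algebra $\fu$ of a unipotent $F$-subgroup $U$ and an element $f\in\fg(F)$, such that the radical of
\[
 \beta_f(A,B)=\tr(f[A,B])
\]
on $\fu$ contains $[\fu,\fu]$. There is then a unique irreducible smooth unitary representation $\omega$ of $U(\A)$ on which the radical acts by $\exp A\mapsto\be(\tr fA)$. It has a $U(F)$-invariant functional $\theta$, unique up to a scalar.

Let $R\subset G$ normalize $U$ and centralize $f$. For us $R$ is $\U(W')$ or a semidirect product of it with a unipotent group, so it has no rational characters. A unitary extension of $\omega$ to $U(\A)\rtimes R(\A)$ is \emph{automorphic} if $\theta$ is $R(F)$-invariant. For such an extension, for $\Phi\in\omega$, and for $\varphi$ smooth of uniform moderate growth on $[G]$, put
\[
 \cT_\Phi\varphi(g)=\int_{[U]}\varphi(ug)\,\overline{\theta(\omega(ug)\Phi)}\,du\qquad(g\in R(\A)).
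\]
For an invariant space $\cV$, let $\cD_\fu(\cV)$ be the span of these functions. It is an invariant space of smooth functions of uniform moderate growth on $[R]$.

At a split place, each datum used below has a maximal isotropic subspace stable under $R(F_v)$. Inducing from it, and letting $R(F_v)$ act by unitarily normalized conjugation, gives the \emph{geometric} extension $\omega_v^\circ$. The Fourier transform shows that it does not depend on the subspace. An automorphic extension has \emph{type} $\xi$, a Hecke character of $E$, if it equals $(\xi_w\circ\det)\otimes\omega_v^\circ$ at almost all split places. The type determines the extension, since an automorphic character that is trivial at almost all split places is trivial. For a smooth representation $\pi$ of $G(F_v)$, put
\[
 J_\fu(\pi)=|{\det}_\fu|^{-1/2}\otimes(\pi\otimes\overline{\omega^\circ_v})_{U(F_v)} .
\]

Fix $\jmath\in E^\times$ of trace zero. Let $W_{k,S}$ have basis $x_1,\dots,x_k$, with $\langle x_i,x_j\rangle=(-1)^iS\jmath^k$ if $i+j=k+1$ and $\langle x_i,x_j\rangle=0$ otherwise. Define
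\[
 fx_i=x_{i+1},\qquad Hx_i=(k+1-2i)x_i\qquad(x_{k+1}=0).
\]
If $W$ is an orthogonal sum of such spaces and a space $W'$, we add these operators and extend them by zero on $W'$. Every nilpotent $f\in\fg(F)$ arises in this way with $W'=0$, by the Jacobson--Morozov theorem.

Let $\fg^H_{\ge1}$ be the sum of the eigenspaces of $\ad H$ with eigenvalue at least $1$. Then $(\fg^H_{\ge1},f)$ is a Heisenberg datum for $R=\U(W')$. We write $\cD_f$ for the corresponding operation. By the Stone--von Neumann theorem, $\cD_f(\cV)\ne0$ if and only if the Fourier coefficient attached to $f$, that is, to the character $\be(\tr f\,\cdot)$ of $\exp\fg^H_{\ge2}$, is nonzero on $\cV$.

For $W=W_{k,S}\perp W'$ we write $\cD_S=\cD_f$, with the following extension. If $k$ is odd, $\omega$ is a character and we extend it trivially. If $k$ is even, $\fg^H_1\simeq W'$ and we take the Weil representation with splitting character $\chi$. The type is $\chi_k$ in both cases.

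We use the uniqueness of Bessel and Fourier--Jacobi models: at every place, and for irreducible $\Pi_v$ and $\sigma_v$,
\begin{equation}\label{eq:unique}
 \dim\Hom_{U(F_v)\rtimes\U(W')(F_v)}(\Pi_v\otimes\overline{\omega_v},\sigma_v)\le1 .
\end{equation}
See \cite{AGRS,SZ,Sun}, \cite[\S\S15--16]{GGP} and \cite{JSZ,LS,YLiu}.

\subsection{Exchange and vanishing}
We call $\fu'\subset\fu$ \emph{coisotropic} if it contains its own $\beta_f$-orthogonal in $\fu$. Then $(\fu',f)$ is again a Heisenberg datum.

\begin{lem}\label{lem:exchange}
Let $\fu'\subset\fu$ be coisotropic and $R$-stable. Then $\fu$ and $\fu'$ admit automorphic extensions of the same types. For extensions of equal type, $\cD_\fu(\cV)\approx\cD_{\fu'}(\cV)$. At a split place, $J_\fu(\pi)\simeq J_{\fu'}(\pi)$.
\end{lem}

\begin{proof}
The representation $\omega$ is the space of Schwartz sections induced from $\omega'$, and $\theta(\Phi)=\sum_{\gamma\in U'(F)\backslash U(F)}\theta'(\Phi(\gamma))$. Normalized induction matches the extensions, and it matches the geometric ones. Unfolding gives
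\[
 \cT_\Phi\varphi(g)=\int_{U'(\A)\backslash U(\A)}\cT'_{\Phi(y)}(y\varphi)(g)\,dy .
\]
By moderate growth this converges locally uniformly in $g$, which gives one inclusion. Letting $\Phi$ concentrate at $y=1$ gives the other. Locally, the same integral identifies the two spaces of coinvariants, and it changes the action of $R(F_v)$ by $|{\det}_{\fu/\fu'}|^{1/2}$.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $\psi$ have depth $k$. Let $\fn\subset\mathfrak{gl}_N(E_w)$ be the Lie algebra of a unipotent group, and let $\phi\in\mathfrak{gl}_N(E_w)$ be orthogonal to $[\fn,\fn]$ for the trace form. If $\pi_{\psi,v}$ has nonzero coinvariants for the character $\be_v(\tr\phi\,\cdot)$ of $\exp\fn$, then some $x\in\phi+\fn^\perp$ satisfies $x^k=0$.
\end{lem}

\begin{proof}
The representation is induced from a character of a parabolic subgroup $Q$ with $k$ blocks. By the localization principle \cite[\S6]{BZ}, some orbit of $\exp\fn$ on $Q\backslash\GL_N$ carries an equivariant distribution. So $\phi$ is orthogonal to $\fn\cap\mathfrak q'$ for a conjugate $\mathfrak q'$ of $\operatorname{Lie}Q$. This means $\phi\in\fn^\perp+\mathfrak q'^\perp$. The space $\mathfrak q'^\perp$ is the nilradical of $\mathfrak q'$, and its elements satisfy $x^k=0$.
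\end{proof}

If $f^k\ne0$, then every $x\in f+\fg^H_{\ge-1}$ has $x^k\ne0$. Hence descents of depth greater than $k$ vanish on $\cA_\psi(W)$.

\begin{prop}\label{prop:deform}
Let $\psi$ have depth $k$.
\begin{enumerate}
\item If $W=W_{k,S}\perp W'$, then $(\pi_{\psi,v}\otimes\overline{\omega_v})_{U(F_v)}\simeq\pi_{\psi^-,v}$ for almost all split $v$.
\item If $W=W_{k,-S}\perp W_{k,S}\perp W'$ and $\cE\subset\cA_\psi(W)$ is irreducible, then $\cD_f(\cE)\approx\cW_k(\cE)$ for the extension of trivial type.
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), let $I=W_{k,S}\otimes_EE_w$, and let $Z\in\mathfrak{gl}_N(E_w)$ be $1$ on $I$ and $0$ on $W'$. In case (2), write $W_{k,-S}\perp W_{k,S}=I\oplus I^*$ as the sum of the diagonal and the antidiagonal. These are isotropic. Let $Z$ be $1,-1,0$ on $I,I^*,W'$. In both cases $Z$ commutes with $H$, $f$ and $\U(W')$, we have $f^k=0$, and $f$ has a single Jordan block on $I$ and on $I^*$.

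For $t\ge0$ put $\fu_t=\fg^{H+tZ}_{\ge1}$. This space changes at finitely many $t$. Fix one of them, and let subscripts refer to the grading by $H+tZ$. The radical of $\beta_f$ on $\fu_t$ is $\fg_{>1}\oplus\fr$, where $\fr=\fg_1\cap\ker\ad f$. The $H$-weights on $\fr$ are at most $0$, so its $Z$-weights are positive, and $\fr=0$ if $t=0$. The form $\beta_f$ pairs opposite $Z$-weights. Therefore $\fu_{t+\varepsilon}$ and $\fu_{t-\varepsilon}\oplus\fr$ are coisotropic in $\fu_t$ for small $\varepsilon>0$.

We claim that $\exp\fr$ acts trivially on the $(\fg_{>1},f)$-coinvariants of $\pi_{\psi,v}$. Otherwise Lemma~\ref{lem:vanish}, applied to $\fg_{>1}\oplus\fr$, gives
\[
 x=f+y+z,\qquad x^k=0,\qquad y\in\fg_{-1},\quad z\in\fg_{>-1},\quad\tr(y\fr)\ne0 .
\]
The component of $x^k$ of weight $1-2k$ is $A(y)=\sum_{i=0}^{k-1}f^iyf^{k-1-i}$, so $A(y)=0$. The operator $A$ is self-adjoint for the trace form. It therefore suffices to show that $\fr$ lies in its image.

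Let $p$ send the last vector of a Jordan basis of $I$ to the first, and kill the other basis vectors and the other summands. Then $A(p)$ is the projection onto $I$. Similarly, the projection onto $I^*$ is $A(p^*)$ for some $p^*$. An element $r\in\fr$ is a sum of maps that commute with $f$ and go into $I$ or out of $I^*$. Such a map equals $A(pr)$ or $A(rp^*)$. This proves the claim.

In case (2), the claim at one split place shows that all nontrivial Fourier coefficients along $\fr$ vanish. Thus in both cases we may add $\fr$ to $\fu_{t-\varepsilon}$, and Lemma~\ref{lem:exchange} takes us from $\fu_{t-\varepsilon}$ to $\fu_{t+\varepsilon}$. For large $t$, the datum $(\fu_t,f)$ is the unipotent radical of the stabilizer of $I$ together with a Whittaker datum of $\GL(I)$. This proves (2).

In case (1) we have $\det_{\fu_0}=1$, and the only nonzero $\fr$ is $\Hom(W',E_wx_k)$, with determinant $\det^{-1}$. So $J_{\fu_0}(\pi_{\psi,v})$ is the twist by $\nu^{-1/2}$ of the Whittaker coinvariants on $\GL_k$ of the normalized Jacquet module of type $(k,N-k)$. As in Lemma~\ref{lem:jacquet}, these coinvariants are obtained by removing the first element of each $\Delta_a$. Hence $J_{\fu_0}(\pi_{\psi,v})=\times\,\xi\circ\det_{d_i-1}$. The type contributes the twist by $\chi_{k,w}^{-1}$.
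\end{proof}

\subsection{Composition of descents}
Let $W=W_1\perp W_2\perp W'$, where $W_1=W_{k,S}$ and $W_2$ is a sum of spaces $W_{k',S'}$ with $k'\le k$. Write $f=f_1+f_2$ and $H=H_1+H_2$ accordingly.

\begin{prop}\label{prop:compose}
We have $\cD_{f_2}(\cD_S(\cV))\approx\cD_f(\cV)$, where the type on the right is the product of the two types on the left.
\end{prop}

\begin{proof}
Write $\fg=\mathfrak a\oplus\fm\oplus\mathfrak b$, where $\mathfrak a$ and $\mathfrak b$ are the Lie algebras of $\U(W_1)$ and $\U(W_2\perp W')$, and $\fm$ is the off-diagonal part. For $0<t\le1$ put
\[
 \fu_t=\mathfrak a^{H_1}_{\ge1}\oplus\fm^{H_1+tH_2}_{\ge1}\oplus\mathfrak b^{H_2}_{\ge1}.
\]
Then $[\fu_t,\fu_t]\subset\mathfrak a^{H_1}_{\ge2}\oplus\fm^{H_1+tH_2}_{>1}\oplus\mathfrak b^{H_2}_{\ge2}$, and this space lies in the radical of $\beta_f$. So $(\fu_t,f)$ is a Heisenberg datum, and $\fu_1=\fg^H_{\ge1}$.

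Let $\fm_1$ be the weight one space of $H_1+tH_2$ in $\fm$. On $\fm\cap\ker\ad f_1$ the $H_1$-weight is $1-k$ and the $H_2$-weights are at most $k-1$. Thus $\beta_{f_1}$ is nondegenerate on $\fm_1$, where it pairs opposite $H_2$-weights. For $t<1$ the form $\beta_{f_2}$ vanishes on $\fm_1$, so both $\fu_{t\pm\varepsilon}$ are coisotropic in $\fu_t$.

For $t=1$, the form $\beta_f$ is nondegenerate on $\fm_1$, and $\beta_{f_2}$ pairs $H_2$-weights with sum $2$. The part of $\fm_1$ of negative $H_2$-weight is therefore orthogonal to the part of nonpositive weight. By the nondegeneracy of $\beta_{f_1}$ their dimensions are complementary. So $\fu_{1-\varepsilon}$ is coisotropic in $\fu_1$. Lemma~\ref{lem:exchange} now gives $\cD_f(\cV)\approx\cD_{\fu_\varepsilon}(\cV)$.

Put $\mathfrak v=\mathfrak a^{H_1}_{\ge1}\oplus\fm^{H_1+\varepsilon H_2}_{\ge1}$ and $U_2=\exp\mathfrak b^{H_2}_{\ge1}$. Then $\mathfrak v$ is coisotropic in $(\fg^{H_1}_{\ge1},f_1)$ and stable under $R=U_2\rtimes\U(W')$. By Lemma~\ref{lem:exchange}, the restriction of $\cD_S(\cV)$ to $R(\A)$ has the same closure as $\cD_{\mathfrak v}(\cV)$. The group $U_2$ acts trivially on $\mathfrak v$ modulo its radical. It also acts trivially on the Heisenberg representation of $\mathfrak v$, because this is true of the geometric extension. Hence the Heisenberg representation of $\fu_\varepsilon$ is the tensor product of those of $\mathfrak v$ and $U_2$. Integrating over $[U_2]$ gives the assertion.
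\end{proof}

\section{Square-integrability}\label{sec:L2}

\begin{lem}\label{lem:HN}
Let $\Xi\ne0$ be an invariant space of automorphic forms on $\GL_n(\A_E)$ with cuspidal support $X$. There is a decomposition $X=X_1+\dots+X_a$ into segments of weakly decreasing slopes such that the $(X_1,\dots,X_a)$-component is nonzero on $\Xi$ and square-integrable on each factor.
\end{lem}

\begin{proof}
Consider the nonempty $X'\subset X$ for which the $(X',X-X')$-component is nonzero, including $X'=X$. Choose $X_1$ among them of maximal slope, and then of minimal degree. By Langlands' criterion the first factor is square-integrable, so $X_1$ is a segment. Apply induction to the second factor. The slope of $X_2$ is at most that of $X_1$, because $X_1+X_2$ was one of the candidates.
\end{proof}

\begin{lem}\label{lem:positive}
Let $\cV$ be an invariant space of automorphic forms with support $[\psi]$, where $\psi$ is elliptic. If $\cV\not\subset L^2$, there is a segment $X$ of positive slope such that $\cV^X\ne0$ and the components $\varphi^X$ are square-integrable on $\GL_n$.
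\end{lem}

\begin{proof}
Among the nonempty $X$ with $\cV^X\ne0$, choose one of maximal slope and then of minimal degree. As above, it is a segment with the required square-integrability. Its slope is nonnegative by \eqref{eq:L2}.

Suppose that the slope is zero. Then all slopes occurring for $\cV^X$ are nonpositive. Repeat the construction with $\cV^X$ until a nonzero square-integrable space is reached. We obtain
\[
 [\psi]=[\psi_0]+\sum_j(X_j+X_j^*),
\]
with at least one $X_j$, and each $X_j$ is a segment of slope zero. Its members are twists of some $\mu_i$ by real powers of $\nu$, so $X_j^*=X_j$. Thus $\psi$ has a repeated term, a contradiction.
\end{proof}

\begin{prop}\label{prop:L2}
Let $\psi$ be elliptic. Let $\cV$ be an invariant space of smooth functions of uniform moderate growth on $[\U(W)]$ that is $\pi_{\psi,v}$-isotypic for almost all split $v$. Then $\cV\subset\cA_\psi(W)$.
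\end{prop}

\begin{proof}
We first show that $\cV$ consists of automorphic forms. Let $P$ be a standard parabolic subgroup, possibly the whole group, with Levi factor $M$. Write $M(\A)=M(\A)^1\times A_M$. Let $\tau$ be an irreducible cuspidal representation of $M(\A)/A_M$. For $\varphi\in\cV$ and $\xi\in\tau$, consider
\[
 c(a)=\delta_P(a)^{-1/2}\int_{M(F)\backslash M(\A)^1}\varphi_P(am)\overline{\xi(m)}\,dm\qquad(a\in A_M).
\]
Choose two of the given places $v,v'$, with different residue characteristics. The Jacquet modules of $\pi_{\psi,v}$ and $\pi_{\psi,v'}$ have finite length. So the translates of $c$ by the image in $A_M$ of the centre of $M(F_v)\times M(F_{v'})$ span a space whose dimension is bounded independently of $\tau$, $\xi$ and $\varphi$. That image is dense. Hence $c$ is an exponential polynomial of bounded degree.

Let $\lambda$ be one of its exponents. The terms of top degree show that the representation induced from $\tau_\lambda$ has the Satake parameters of $\pi_{\psi,v}$ at almost all split places. By Lemma~\ref{lem:smo}, the cuspidal datum $\tau_\lambda$ has support $[\psi]$. By Theorem~\ref{thm:arthur}, it then gives the infinitesimal character determined by $[\psi]$. A fixed power of the corresponding maximal ideal in the centre of the enveloping algebra thus kills all cuspidal components of $\varphi$. It therefore kills $\varphi$ \cite[I.3.4]{MW95}.

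So $\cV$ consists of automorphic forms and has support $[\psi]$. If $\cV\not\subset L^2$, Lemma~\ref{lem:positive} gives a segment in $[\psi]$ of positive slope. This slope lies in $\frac12\mathbb Z$, which contradicts Lemma~\ref{lem:jacquet}(2).
\end{proof}

\section{Residual representations}\label{sec:residual}

In this section and the next, we fix distinct pairs $(\mu_i,d_i)$, $1\le i\le l$, with
\[
 d_1\ge\dots\ge d_l\ge0,\qquad\sum m_id_i=N=\dim W,
\]
and with $\mu_i$ of sign $(-1)^{N+d_i}$. Note that $d_i=0$ is allowed. Put $s_i=(d_i+1)/2$ and, for $0\le r\le l$,
\[
 \psi_r=\mathop{\boxplus}_{i\le r}\mu_i[d_i+2]\ \boxplus\ \mathop{\boxplus}_{i>r}\mu_i[d_i],\qquad
 B_r=\sum_{i\le r}\mu_i\nu^{-s_i},\qquad W^{(r)}=W\perp\HH^{\deg B_r}.
\]
Because of the ordering, each $\psi_r$ is an elliptic parameter for $\U(W^{(r)})$. The depth of $\psi_l$ is $k=\deg B_l$.

\begin{lem}\label{lem:B}
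We have $\cW_k=\cW^{B_l}$ on $\cA_{\psi_l}(W^{(l)})$, and $\cW^{B_{r+1}}=0$ on $\cA_{\psi_r}(W^{(r)})$.
\end{lem}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:jacquet}(1) and~\ref{lem:smo}. If the second failed, Lemma~\ref{lem:jacquet}(1) would put $\mu_{r+1,w}\nu^{-s_{r+1}}$ inside $\sum_{i>r}\mu_{i,w}\nu^{1-s_i}$. The former has an exponent at most $-s_{r+1}$, whereas all exponents of the latter exceed $\frac12-s_{r+1}$.
\end{proof}

\begin{prop}\label{prop:ascent}
For every irreducible $\sigma\subset\cA_{\psi_0}(W)$ there is an irreducible $\cE\subset\cA_{\psi_l}(W^{(l)})$ with $\cW_k(\cE)=\sigma$.
\end{prop}

\begin{proof}
Starting from $\sigma_0=\sigma$, we construct irreducible $\sigma_r\subset\cA_{\psi_r}(W^{(r)})$ with $\cW^{B_r}(\sigma_r)=\sigma$. By Lemma~\ref{lem:B} we can then take $\cE=\sigma_l$.

Suppose that $\sigma_r$ is given, and put $\mu=\mu_{r+1}$, $m=m_{r+1}$ and $s_0=s_{r+1}$. Let $\Eis(\phi,s)$ be the Eisenstein series on $\U(W^{(r+1)})$ attached to a $K$-finite flat section $\phi_s$ of $\mu\nu^s\rtimes\sigma_r$. We use its meromorphic continuation and the formula for its constant terms from \cite{BL}. Since $\mu$ is cuspidal, the constant term along $P_n$ is a sum of terms with support
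\[
 \text{(a) }\ \mu\nu^s+X',\qquad\text{(b) }\ X',\qquad\text{(c) }\ X'+\mu\nu^{-s}
\]
on $\GL_n$. Here $X'=\emptyset$ or $\sigma_r^{X'}\ne0$. Each term is obtained from the $X'$-component of $\phi_s$ by an intertwining operator followed by an Eisenstein series on the Levi factor. For $X'=\emptyset$, the term (a) is $\phi_s$ itself. By \eqref{eq:L2}, $e(X')<0$ unless $X'=\emptyset$.

\emph{Step 1: polar coefficients are square-integrable.}
Let $\varphi$ be a Laurent coefficient of negative degree at $s_0$. It has support $[\psi_{r+1}]$. Suppose that it is not square-integrable. By Lemma~\ref{lem:positive}, $\varphi^X\ne0$ for a segment $X$ of positive slope. Only terms of type (a) can contribute to $\varphi^X$. So $X=\{\mu\nu^b,\dots,\mu\nu^{b'}\}$ contains $\mu\nu^{s_0}$, and $b+b'\ge1$. Then
\[
 \frac{e(X')}{m}=\frac{(b'-b)(b+b'-1)}2+(b'-s_0)\ge0 .
\]
Hence $X'=\emptyset$, and $\varphi^X$ is a polar coefficient of the holomorphic family $\phi_s$. This is a contradiction. Thus $\varphi\in\cA_{\psi_{r+1}}(W^{(r+1)})$.

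\emph{Step 2: the Whittaker coefficient.}
Apply $\cW^{B_{r+1}}$ to a Laurent coefficient at $s_0$. Terms (a) do not contribute, since all exponents in $B_{r+1}$ are negative. Terms (b) do not contribute, by Lemma~\ref{lem:B}. What remains is the Laurent coefficient of the Whittaker coefficient $\mathcal J(\phi,s)$ of the term (c) with $X'=B_r$.

For large $\operatorname{Re}s$, this Whittaker coefficient unfolds to a Jacquet integral on $\GL_n$. Combining it with the intertwining integral, we get
\begin{equation}\label{eq:J}
 \mathcal J(\phi,s)(g)=\int_{V_m(\A)}(\cW_\mu\otimes\cW^{B_r})\phi_s(w_0ug)\,\overline{\be'(u)}\,du .
\end{equation}
Here $\cW_\mu$ is a Whittaker coefficient of $\mu$, and $w_0$ represents the open cell for $P_m$ and centralizes $\U(W^{(r)})$. The character $\be'$ is the Whittaker character on the root $(m,m+1)$ of $\GL_n$; it is trivial if $r=0$. The group $\U(W)$ normalizes $V_m$ and fixes $\be'$. So all Laurent coefficients of $\mathcal J(\phi,s)$, and their translates, restrict to elements of $\sigma$.

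It now suffices to find $\phi$ for which $\mathcal J(\phi,s)$ has a pole at $s_0$. Indeed, some polar coefficient $\varphi$ then has $\cW^{B_{r+1}}\varphi\ne0$, and we take for $\sigma_{r+1}$ a suitable irreducible summand of the representation it generates.

\emph{Step 3: the pole.}
Let $\Sigma$ be a large finite set of places, containing the archimedean ones, such that $\cW^{B_r}$ is nonzero at the identity on some vector of $\sigma_r$ spherical outside $\Sigma$. Take $\phi$ spherical outside $\Sigma$.

For $v\notin\Sigma$, the spherical Hecke algebra of $\GL_{\deg B_r}(E_v)$ acts on the $B_r$-Whittaker coefficient of such a vector through a local Artin algebra. We check that it acts by scalars. The Hecke algebras of $\U(W^{(r)})$ and $\U(W)$ act by scalars. Hence the product of the Hecke polynomials that reduce to those of $B_{r,w}$ and $B^*_{r,w}$ has scalar coefficients. The two reductions are coprime, since their roots have exponents of opposite signs. By the uniqueness in Hensel's lemma, both polynomials are scalar.

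We may therefore use the formulas of Gindikin--Karpelevich and Casselman--Shalika \cite{CS}. Put $L_i(s)=L^\Sigma(s,\mu\times\mu_i^\vee)$, which equals $L^\Sigma(s,\mu_i\times\mu^\vee)$ by conjugate self-duality. Put $L_{\As}(s)=L^\Sigma(s,\mu,\As^{(-1)^N})$. The intertwining operator contributes
\[
 \prod_{i\le r}\frac{L_i(s+s_i)}{L_i(s+s_i+1)}\cdot\prod_{i=1}^l\frac{L_i(s-s_i+1)}{L_i(s+s_i)}\cdot\frac{L_{\As}(2s)}{L_{\As}(2s+1)},
\]
and the Jacquet integral contributes $\prod_{i\le r}L_i(s-s_i+1)^{-1}$. Thus $\mathcal J(\phi,s)(1)=\gamma(s)\mathcal J_\Sigma(\phi,s)$, where $\mathcal J_\Sigma$ is the integral \eqref{eq:J} over $V_m(F_\Sigma)$ and
\[
 \gamma(s)=\frac{L_{\As}(2s)}{L_{\As}(2s+1)}\ \prod_{i\le r}\frac1{L_i(s+s_i+1)}\ \prod_{i>r}\frac{L_i(s-s_i+1)}{L_i(s+s_i)} .
\]

At $s=s_0$ all arguments are real and at least $1$. In that range $L_i$ has no zero, and it has a pole only at $1$ when $\mu_i\simeq\mu$ \cite{JS,Sh}. If $\mu_i\simeq\mu$ and $i\ne r+1$, the arguments of $L_i$ exceed $1$. If $d_{r+1}>0$, the factor with $i=r+1$ has a simple pole, and the Asai factors are finite and nonzero. If $d_{r+1}=0$, the factor with $i=r+1$ is $1$, and $L_{\As}(2s)$ has a pole at $s_0=\frac12$ because $\mu$ has sign $(-1)^N$. In both cases $\gamma$ has a pole at $s_0$.

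Finally, $\mathcal J_\Sigma$ is the composite of an intertwining operator and a Jacquet integral. It is therefore a meromorphic family of continuous functionals on smooth sections \cite[Chapters~10 and~15]{Wa}. On a suitable holomorphic section supported in the open cell it is a nonzero constant. By density, it cannot vanish at $s_0$ on all $K$-finite flat sections. This gives the required $\phi$.
\end{proof}

\section{Irreducibility}\label{sec:socle}

\subsection{Socles of induced representations}

\begin{lem}\label{lem:socle}
Let $v$ be any place. Let $\pi=\pi_0\nu^{-s}$, where $\pi_0$ is an irreducible unitary generic representation of $\GL_m(E_v)$ and $s\ge\frac12$. For every irreducible representation $\sigma$ of $\U(W)(F_v)$, the representation $\pi\rtimes\sigma$ has a unique irreducible subrepresentation. Its isomorphism class determines that of $\sigma$.
\end{lem}

\begin{proof}
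The representation $\pi_0$ is induced from essentially square-integrable representations with exponents in $(-\frac12,\frac12)$. This has two consequences. First, $\pi\times\pi$ is irreducible. Second, the intertwining operator $A(z):\pi^*\nu^z\times\pi\to\pi\times\pi^*\nu^z$ is holomorphic at $z=0$.

Let $\Lambda$ be a finite direct sum of irreducible representations of $\U(W)(F_v)$. Let $M$ be the leading Laurent coefficient at $0$ of
\[
 M(z):\pi^*\nu^z\rtimes\Lambda\to\pi\nu^{-z}\rtimes\Lambda .
\]
Let $\cS\subset\pi\rtimes\Lambda$ be a subrepresentation, and let $\Lambda'\subset\Lambda$ be the smallest subrepresentation with $\cS\subset\pi\rtimes\Lambda'$. We claim that
\begin{equation}\label{eq:socle}
 M(\pi^*\rtimes\Lambda')\subset\cS .
\end{equation}

The standard operator $\pi^*\nu^z\rtimes(\pi\rtimes\Lambda)\to\pi\nu^{-z}\rtimes(\pi\rtimes\Lambda)$ preserves the $\cS$-valued sections. It factors as $C(z)\circ(1\rtimes M(z))\circ A(z)$, where $C(z)$ is induced from $\pi\times\pi\nu^{-z}\to\pi\nu^{-z}\times\pi$. The leading coefficient of $C(z)$ is a nonzero scalar by Schur's lemma. Take the coefficient whose degree is the sum of the orders of $C$ and $M$. With $T=M^{-1}(\cS)$, we obtain
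\[
 A(0)(\pi^*\rtimes\cS)\subset\pi\rtimes T .
\]

Let $I_1,I_2$ be the isotropic subspaces carrying the two general linear factors, and let $w_1$ exchange them. Put $G_1=\U((I_1\oplus I_1^*)\perp W)$. Let $\overline V$ be the unipotent radical of the stabilizer of $I_1^*$ in the large group. It contains $\overline V_{12}=\Hom(I_1,I_2)$ and $\overline V_1=\overline V\cap G_1$. Take $\phi\in\pi^*\rtimes\cS$ supported in the open cell, with
\[
 \phi(\bar u)=\Phi(\bar u)\,y\otimes\zeta\qquad(\Phi\in C_c^\infty(\overline V),\ y\in\pi^*,\ \zeta\in\cS).
\]
Regard $\phi$ as having values in $\pi^*\otimes\pi\otimes\Lambda$, by evaluating elements of $\cS$ at the identity. By the inclusion above, the function
\[
 G_1\ni g\longmapsto(A(0)\phi)(w_1^{-1}g)=\int_{\overline V_{12}}\phi(\bar ug)\,d\bar u
\]
lies in $\pi\mathbin{\widehat\otimes}T$.

The element $\bar ug$ is in the open cell exactly when $(\bar ug)^{-1}I_1$ pairs perfectly with $I_1^*$. This condition does not depend on $\bar u$, since $g$ fixes $I_2$ and $I_2\perp I_1^*$. So our function is supported in the open cell of $G_1$. On $\overline V_1$ it equals $\Phi'\cdot y\otimes\zeta(1)$, where $\Phi'=\int_{\overline V_{12}}\Phi$ is an arbitrary element of $C_c^\infty(\overline V_1)$.

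Now apply functionals on $\pi$. The resulting images of the vectors $\zeta(1)$ span a dense subspace of $\Lambda'$. Hence $T$ contains every section of $\pi^*\rtimes\Lambda'$ that is compactly supported in the open cell. These sections generate $\pi^*\rtimes\Lambda'$, by a partition of unity. This proves \eqref{eq:socle}.

For $\Lambda=\sigma$, it follows that every nonzero subrepresentation contains the nonzero image of $M$. This is the first assertion. Suppose that an irreducible $\cS$ embeds in both $\pi\rtimes\sigma$ and $\pi\rtimes\sigma'$, where $\sigma\not\simeq\sigma'$. Embed it diagonally for $\Lambda=\sigma\oplus\sigma'$. Then $\Lambda'=\Lambda$. The operator $M$ respects the two summands and is nonzero on one of them. By \eqref{eq:socle}, $\cS$ meets that summand nontrivially, which is absurd.
\end{proof}

\subsection{Constant terms}
Write $B_l=Y_1+\dots+Y_a$, where all members of $Y_j$ have the same exponent and these exponents strictly decrease with $j$. Thus $Y_1$ corresponds to the smallest $d_i$.

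\begin{lem}\label{lem:order}
Let $\Xi$ be an invariant space of automorphic forms on $\GL_k(\A_E)$ with cuspidal support $B_l$. If the $(Y_1,\dots,Y_a)$-component vanishes on $\Xi$, then so does the Whittaker coefficient.
\end{lem}

\begin{proof}
Fix a finite place $w$. We show that $\Xi$ has no Whittaker coinvariants at $w$, by induction on the number of ordered decompositions of $B_l$ whose component is nonzero on $\Xi$.

If $\Xi\ne0$, take a decomposition $(X_j)$ from Lemma~\ref{lem:HN}. If every $X_j$ had one element, it would refine $(Y_1,\dots,Y_a)$, contrary to the hypothesis. So some $X_j$ gives a noncuspidal Speh representation, which is not generic at $w$. The image of $\Xi$ under this component therefore lies in an induced representation without Whittaker coinvariants. The kernel satisfies the induction hypothesis, and taking coinvariants is exact.
\end{proof}

\begin{prop}\label{prop:isotypic}
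Let $\cE\subset\cA_{\psi_l}(W^{(l)})$ be irreducible with $\cW_k(\cE)\ne0$. Then $\cW_k(\cE)$ is an isotypic subrepresentation of $\cA_{\psi_0}(W)$. Its type determines the isomorphism class of $\cE$.
\end{prop}

\begin{proof}
Put $\cV_0=\cE$ and $\cV_j=\cV_{j-1}^{Y_j}$. Let $\lambda$ be a compactly supported measure on $\U(W)(\A)$ that annihilates $\cV_a$. Integrating the components $\varphi^{B_l}$ against $\lambda$ gives a space $\Xi$ as in Lemma~\ref{lem:order}. By that lemma and Lemma~\ref{lem:B}, $\lambda$ annihilates $\cW_k(\cE)$. So $\cW_k(\cE)$ lies in the closure of $\cV_a$.

Next we show by induction that $\cV_j$ is square-integrable. It has support $[\psi_r]$ for a suitable $r$. If it is not square-integrable, Lemma~\ref{lem:positive} gives $X=\{\mu\nu^b,\dots,\mu\nu^{b'}\}$ with $b+b'>0$ and $\cV_{j-1}^{Y_j+X}\ne0$. By Lemma~\ref{lem:HN} and \eqref{eq:L2}, $Y_j+X$ is a sum of segments of negative slope. The segment containing $\mu\nu^{b'}$ must also contain $\mu\nu^{-b'}$ and $\mu\nu^{-b'-1}$. Neither belongs to $X$. They cannot both belong to $Y_j$, which has a single exponent. This is a contradiction.

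Let $\tau\subset\cV_{j-1}$ and $\tau'\subset\tau^{Y_j}$ be irreducible. Project the $Y_j$-component to $\tau'$, take a nonzero cuspidal component on the general linear factor, and keep the terms of top degree in the logarithms. This gives embeddings
\[
 \tau_v\hookrightarrow\Bigl(\mathop{\times}_{\rho\in Y_j}\rho_v\Bigr)\rtimes\tau'_v
\]
at all places $v$. The product in parentheses is a twist of an irreducible unitary generic representation, so the order of its factors is irrelevant. By Lemma~\ref{lem:socle}, the classes of $\tau$ and $\tau'$ determine each other. By induction, $\cV_a$ is isotypic, and its type determines $\cE$.
\end{proof}

\section{The global correspondence}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Pi\subset\cA_\psi(W)$ be irreducible. By Proposition~\ref{prop:deform}(1), $\cD_S(\Pi)$ is $\pi_{\psi^-,v}$-isotypic at almost all split places. The parameter $\psi^-$ is elliptic for $\U(W')$. So $\cD_S(\Pi)\subset\cA_{\psi^-}(W')$ by Proposition~\ref{prop:L2}.

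Put
\[
 W^+=W_{k,-S}\perp W\simeq W'\perp\HH^k,\qquad\psi^+=\mathop{\boxplus}_i(\mu_i\otimes\chi_k^{-1})[d_i+1].
\]
Let $\cD'$ be the descent from $W^+$ to $W$ of index $-S$, formed with $\chi^{-1}$ in place of $\chi$. By what we have just shown, it maps $\cA_{\psi^+}(W^+)$ into $\cA_\psi(W)$. Propositions~\ref{prop:compose} and~\ref{prop:deform}(2) give
\begin{equation}\label{eq:triangle}
 \cD_S(\cD'(\cE))=\cW_k(\cE)
\end{equation}
for every irreducible $\cE\subset\cA_{\psi^+}(W^+)$. Sections~\ref{sec:residual} and~\ref{sec:socle} apply to the space $W'$ and the pairs $(\mu_i\otimes\chi_k^{-1},d_i-1)$, with $\psi_0=\psi^-$ and $\psi_l=\psi^+$.

\emph{Surjectivity.}
Let $\sigma\subset\cA_{\psi^-}(W')$ be irreducible, and choose $\cE$ by Proposition~\ref{prop:ascent}. By \eqref{eq:triangle}, some irreducible $\Pi\subset\cD'(\cE)$ has $\cD_S(\Pi)=\sigma$. This proves (2). Projecting $\Pi$ to $\cA^S_\psi(W)$ does not change its descent.

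\emph{Irreducibility.}
Apply the previous paragraph to $\cD'$. It shows that every irreducible $\Pi\subset\cA_\psi(W)$ equals $\cD'(\cE)$ for an irreducible $\cE$. Then $\cD_S(\Pi)$ is isotypic, by \eqref{eq:triangle} and Proposition~\ref{prop:isotypic}. It is multiplicity-free by \eqref{eq:unique}. So it is zero or irreducible, which proves (1).

\emph{Isomorphism classes.}
Let $\Pi_1,\Pi_2$ be irreducible, with nonzero descents $\sigma_1,\sigma_2$. Suppose that $\Pi_1\simeq\Pi_2$ but $\sigma_1\not\simeq\sigma_2$. The graph of an isomorphism is an irreducible subspace of $\Pi_1\oplus\Pi_2$. Its descent projects nontrivially to both $\sigma_1$ and $\sigma_2$, contrary to (1). So $\Pi_1\simeq\Pi_2$ implies $\sigma_1\simeq\sigma_2$, and the same holds for $\cD'$.

Conversely, suppose that $\sigma_1\simeq\sigma_2$, and write $\Pi_j=\cD'(\cE_j)$. Then $\cE_1\simeq\cE_2$ by \eqref{eq:triangle} and Proposition~\ref{prop:isotypic}. Hence $\Pi_1\simeq\Pi_2$.

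\emph{Multiplicities.}
Fix an irreducible $\Pi\subset\cA_\psi^S(W)$ with descent $\sigma$, and let $\ell:\Pi\otimes\overline\omega\to\sigma$ be the map given by $\cT$. For $\iota\in\Hom(\Pi,\cA^S_\psi(W))$, the map $\cT\circ\iota$ has values in the $\sigma$-isotypic subspace. By \eqref{eq:unique} it equals $\iota'\circ\ell$ for a unique $\iota'$. This defines a linear map
\begin{equation}\label{eq:mult}
 \Hom(\Pi,\cA^S_\psi(W))\longrightarrow\Hom(\sigma,\cA_{\psi^-}(W')),\qquad\iota\longmapsto\iota'.
\end{equation}
It is injective by the definition of $\cA^S_\psi(W)$. It is surjective by the paragraphs on surjectivity and on isomorphism classes. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbit}]
We use induction on $\dim W$, the case $W=0$ being trivial. Write $W=W_{k,S}\perp W_2$ and $f=f_1+f_2$, where $k=k_1$ is the depth of $\psi$. Then $f_2$ has type $p(\psi^-)$. Let $\mathcal K\subset\cA_{\psi^-}(W_2)$ be the largest subrepresentation on which the coefficient attached to $f_2$ vanishes. By induction, its orthogonal complement is nonzero and irreducible.

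By Proposition~\ref{prop:compose}, the coefficient attached to $f$ vanishes on $\cV$ if and only if $\cD_S(\cV)\subset\mathcal K$. By the isomorphisms \eqref{eq:mult}, $\cD_S$ identifies the lattice of subrepresentations of $\cA^S_\psi(W)$ with that of $\cA_{\psi^-}(W_2)$. So the quotient of $\cA_\psi(W)$ by the largest such $\cV$ is nonzero and irreducible.
\end{proof}

\section{Comparison with the Hermitian Ikeda lifts}\label{sec:ikeda}

Let $E/F$ be a CM extension, and let $h$ be a primitive Hilbert cusp form of weight $\kappa$. Takeda \cite[\S4.2]{Ta} defines an elliptic parameter $\psi_n(h)=\mu_n[n]$ for $\U_{n,n}$. Here $\mu_n$ is a twist of the base change of $h$. It is cuspidal of rank two, or a sum of two distinct characters if $h$ has CM by $E$. So $\psi_n(h)$ has depth two and $p(\psi_n(h))=(2^n)$.

Let $m$ be even, and take for $\chi$ the splitting character $\chi_-$ of \cite{Ta}. Then $\psi_{m+1}(h)^-=\psi_m(h)$. Yamana's lift of degree $m+1$ lies in $\cA_{\psi_{m+1}(h)}$. The image of $I^\kappa_{m,S}(h;\,\cdot)$ is spanned by its theta components $\cT_\Phi\varphi$ of depth two, with $\Phi$ Gaussian at infinity. These are holomorphic cusp forms of one scalar weight. Theorem~\ref{thm:main}(1) shows again that they have parameter $\psi_m(h)$.

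\begin{proof}[Proof of Corollary~\ref{cor:ikeda}]
Let $\cV_{m,S}$ be the representation generated by the image. We use two facts from \cite{Ta}. First, for every totally positive Hermitian matrix $T$, the $T$-th Fourier coefficient is nonzero on $\cV_{m,S}$ \cite[proof of Proposition~3.4]{Ta}. Second, the constituents of $\cV_{m,S}$ have multiplicity one in the discrete spectrum, which is deduced from Mok's multiplicity formula in \cite[Theorem~6.2]{Ta}.

Let $\Pi\subset\cA_{\psi_m(h)}$ be an irreducible representation generated by a holomorphic cusp form, of any scalar or vector weight. Its $T$-th Fourier coefficient is nonzero for some totally positive $T$. This is the coefficient attached to the nilpotent element $\left(\begin{smallmatrix}0&0\\T&0\end{smallmatrix}\right)$, which has type $(2^m)$. By Corollary~\ref{cor:orbit}, all irreducible subrepresentations of $\cA_{\psi_m(h)}$ on which it is nonzero are isomorphic. One of them lies in $\cV_{m,S}$, so $\Pi\subset\cV_{m,S}$ by multiplicity one.

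Thus $\cV_{m,S}$ contains every holomorphic cusp form with parameter $\psi_m(h)$. Its archimedean component is an irreducible lowest weight module of scalar type, and the image of $I^\kappa_{m,S}(h;\,\cdot)$ is stable under the finite adelic group. So this image is exactly the space of holomorphic vectors in $\cV_{m,S}$.
\end{proof}

\end{document}
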